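\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim*}{Claim}
\renewcommand\Pr{\mathbb P}
\renewcommand\phi{\varphi}
\newcommand\E{\mathbb E}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathcal P}
\newcommand\BB{\mathcal B}
\newcommand\LL{\mathcal L}
\newcommand\eps{\varepsilon}
\newcommand\pH{p_{\mathrm H}}
\newcommand\pT{p_{\mathrm T}}
\newcommand\con{\leftrightarrow}
\newcommand\ncon{\nleftrightarrow}
\DeclareMathOperator\dist{dist}

\begin{document}
\title{Percolation on random Johnson--Mehl and Voronoi tessellations in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, in every dimension $d\ge2$, percolation on the random Johnson--Mehl tessellation occurs if and only if $p$ is strictly larger than the critical probability, and that subcritical clusters have exponential tails. The same holds for the random Voronoi tessellation and its slices. For $d\ge3$, the absence of percolation at the critical point appears to be new even in the Voronoi case.
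\end{abstract}

\section{Introduction and results}

In the crystal growth model of Johnson and Mehl~\cite{JM}, seeds appear in $\R^d$ according to a Poisson process in space and time, and a ball expands at unit speed around each seed. Giving each point of space to the seed whose ball arrives there first, we obtain the \emph{Johnson--Mehl tessellation}. If all the seeds are present from the start, the result is the \emph{random Voronoi tessellation}.

These models can be treated together. Fix $d\ge2$ and $k\ge0$, write points of $\R^{d+k}$ as $z=(w,t)$, and identify $\R^d$ with $\R^d\times\{0\}$. Let $\|z\|$ be either $|w|+|t|$ or $(|w|^2+|t|^2)^{1/2}$, and let $\dist$ be the associated distance. Given a homogeneous Poisson process $\PP$ on $\R^{d+k}$, the \emph{cell} of $z\in\PP$ is
\[
 V_z=\{x\in\R^d:\ \|x-z\|=\dist(x,\PP)\}.
\]
The first norm with $k=1$ gives the Johnson--Mehl tessellation, and either norm with $k=0$ gives the Voronoi tessellation. The second norm gives a $d$-dimensional slice of the Voronoi tessellation of $\R^{d+k}$.

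Colour the points of $\PP$ independently, black with probability $p$ and white otherwise. Let $\BB$ be the union of the cells of the black points, and $C_0$ the component of $\BB$ containing the origin (empty if $0\notin\BB$). Write $\theta(p)$ for the probability that $C_0$ is unbounded and $\chi(p)$ for the expected number of cells in $C_0$, and set
\[
 \pH=\inf\{p:\theta(p)>0\},\qquad \pT=\inf\{p:\chi(p)=\infty\}.
\]

For $d=2$, Bollob\'as and Riordan proved that $\pH=\pT=1/2$, that $\theta(1/2)=0$, and that subcritical clusters have exponential tails, first for Voronoi tessellations~\cite{BR1} and then for Johnson--Mehl tessellations and slices~\cite{BR2}. Much more is now known about the planar Voronoi model, including box-crossing estimates~\cite{Tas} and, according to the preprint~\cite{OAI2}, Cardy's formula. For Voronoi percolation with $d\ge3$, Duminil-Copin, Raoufi and Tassion~\cite{DRT1} proved exponential decay of connection probabilities below $\pH$, and Dembin and Severo~\cite{DS} proved local uniqueness above $\pH$. Neither result covers $p=\pH$. Our aim is to extend the theorem of~\cite{BR2}, critical point included, to every dimension.

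\begin{theorem}\label{main}
For all $d\ge2$ and $k\ge0$, and either norm, $0<\pH=\pT<1$. Moreover, the following hold.

\textup{(i)} $\theta(p)>0$ if and only if $p>\pH$, and $\theta$ is continuous on $[0,1]$.

\textup{(ii)} For each $p<\pH$ there is an $a>0$ such that $\Pr(\mathrm{size}(C_0)\ge n)\le e^{-an}$ for all $n\ge1$. Here the size may be the diameter, the volume or the number of cells.
\end{theorem}

Part (ii) is obtained by adapting~\cite{DRT1}. The substance of the theorem is that $\theta(\pH)=0$.

For bond percolation on $\Z^d$, Kozma and Nitzan~\cite{KN} reduced the corresponding statement to a conjectured inequality on finite graphs. This was proved in 2026 by AI systems~\cite{Led,OAI1}; see the expositions~\cite{Bla,Gou,Jor}. We shall use its hypergraph form, Theorem~\ref{kn} below. The inequality says that if the origin is likely to be joined to a set of `relays', and \emph{each} relay is likely to be joined to a target, then so is the origin. It requires independence, so we can apply it only after conditioning on an environment, roughly the tessellation. Most relays are then good, but a cluster can be very thin, and might meet only bad ones. The method of~\cite{KN} does not rule this out.

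We show that a cluster cannot select a bad environment for most of the region it explores. From this we deduce that any cluster crossing a shell is as dense there as a typical cluster is at its worst scale (Theorem~\ref{density}). A separate argument shows that the typical density cannot tend to zero, and a static renormalization then finishes the proof.

Section~\ref{basic} collects simple facts about the model. In Section~\ref{reduction} we deduce Theorem~\ref{main} from Theorem~\ref{density}, which is proved in Section~\ref{heart}. The last section contains some remarks on what the method does and does not give.

\section{Basic properties}\label{basic}

We write $B_s(x)$ for a closed ball in $\R^d$, with $B_s=B_s(0)$, and use $|\cdot|$ for volume and $\#$ for cardinality. A \emph{domain} is a compact semi-algebraic set $\Omega\subset\R^d$. Thus $\BB\cap\Omega$ has finitely many components, each path-connected. Let $C(S,\Omega)$ be the union of those that meet $S$, and write `$S\con S'$ in $\Omega$' if $C(S,\Omega)$ meets $S'$. The letter $c$ denotes a positive constant that may change from line to line. Constants may depend on $d$, $k$ and $p$.

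For any $z=(w,t)$, any discrete set $\eta$ and any $L\le\infty$, the set
\begin{equation}\label{grain}
 W_z=\{x\in\R^d:\ \|x-z\|\le\min(\dist(x,\eta),L)\}
\end{equation}
is connected or empty. For the Euclidean norm it is convex. For the other it is star-shaped about $w$, by the triangle inequality, as in~\cite{BR2}. In particular, cells are connected. Almost surely every non-empty cell has positive volume: if $w$ and the other points are fixed, at most one value of $|t|$ gives a non-empty cell without interior.

A function is \emph{increasing} if it cannot decrease when black points are added or white points are deleted. By Harris's inequality for Poisson processes (see~\cite{LP}), bounded increasing functions are positively correlated. This remains true when the configuration in some region is fixed.

\begin{lemma}\label{unique}
Almost surely $\BB$ has at most one unbounded component.
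\end{lemma}
\begin{proof}
We follow Burton and Keane~\cite{BK}. By ergodicity the number of unbounded components is a.s.\ constant. Making black all cells meeting $B_M$ gives a law absolutely continuous with respect to the original one, so this number is $0$, $1$ or $\infty$. In the last case there are $M,M'$ such that, with positive probability, the cells meeting $B_M$ are black and lie in $B_{M'}$, and deleting them splits their component into at least three unbounded parts. The expected number of points of $3M'\Z^d\cap B_{n-2M'}$ where this happens has order $n^d$. By the usual count of trifurcations, their number is at most the number of cells meeting $\partial B_n$. This has expectation $O(n^{d-1})$, a contradiction.
\end{proof}

Denote the unbounded component by $C_\infty$. Let $\mathsf U_x(M,s)$ be the event that at most one component of $\BB\cap B_s(x)$ meets both $B_M(x)$ and $\partial B_s(x)$. By Lemma~\ref{unique}, its probability tends to $1$ as $s\to\infty$ with $M$ fixed.

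\begin{lemma}\label{reach}
Suppose that $\theta(p)>0$, and fix $\eps>0$. If $|z|=s\to\infty$, then
$\Pr(0\in C_\infty,\ 0\ncon B_{\eps s}(z)\text{ in }B_s)\to0$.
\end{lemma}
\begin{proof}
Cover $\partial B_s$ by $n=n(\eps)$ rotated copies of the cap $S=B_{\eps s}(z)\cap\partial B_s$. By Harris's inequality, $\Pr(B_M\ncon S\text{ in }B_s)^n\le\Pr(B_M\cap C_\infty=\emptyset)$, which is small if $M$ is large. If $0\in C_\infty$ and $\mathsf U_0(M,s)$ holds, then any component joining $B_M$ to $S$ contains $0$.
\end{proof}

To obtain a finite range of dependence, we shall \emph{truncate} the model at $L$, replacing $\BB$ by the set of points that lie in the cell of a black point $z$ and within distance $L$ of $z$. The truncated model is monotone and invariant under all isometries of $\R^d$. If $L=\log r$, it agrees with the original model on $B_{2r}$ \emph{whp}, that is, with probability tending to $1$ as $r\to\infty$.

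Points $v\in\Z^d$ are called \emph{sites}, and two sites are adjacent if their cubes $Q_v=v+[-\frac12,\frac12]^d$ meet. Let $X_v$ be the coloured process in $Q_v\times\R^k$. Call $v$ \emph{occupied} if $X_v$ has a point with $|t|\le1$, and let $n(v)$ be the distance from $v$ to the nearest occupied site. With $\kappa=2\sqrt d+1$, put
\[
 N(v)=\{u\in\Z^d:\ |u-v|\le\min(n(v),L)+\kappa\}.
\]
To \emph{examine} $v$ is to reveal the $X_u$, $u\in N(v)$, in order of distance from $v$. This can be done without looking outside $N(v)$, and it determines the colouring of $Q_v$.

We \emph{explore} $C=C(o,\Omega)$ as follows. First examine a site whose cube contains $o$. Then, for as long as possible, examine a new site whose cube meets the part of $C$ joined to $o$ within the cubes already examined. If $C\ne\emptyset$, the sites revealed form the \emph{hull}
\[
 H(C)=\bigcup\{N(v):\ Q_v\cap C\ne\emptyset\},
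\]
which is a connected set of sites.

A site $y$ is \emph{nice} if all sites within distance $10\kappa$ of it are occupied, and every cell meeting $B_{2\kappa}(y)$ has volume at least $c_0$. Under the first condition, every point of $B_{9\kappa}(y)$ is within distance $\kappa$ of $\PP$, so these cells lie in $B_{4\kappa}(y)$. Hence niceness depends only on the $X_v$ with $|v-y|\le10\kappa$. By rescaling $\PP$ to have large intensity and then choosing $c_0>0$ small, we may assume that the probability that a site is not nice is below any prescribed constant depending on $d$.

\begin{lemma}\label{nice}
Let $L\ge10\kappa$ and $C=C(o,\Omega)$.

\textup{(a)} If $y\in H(C)$ is nice, then $C$ meets $B_{2\kappa}(y)$. If also $B_{4\kappa}(y)\subset\Omega$, then $|C\cap B_{4\kappa}(y)|\ge c_0$.

\textup{(b)} The probability that a given site lies in a connected set of $n$ sites, at least half of which are not nice, is at most $e^{-n}$.
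\end{lemma}
\begin{proof}
Let $y\in N(v)$, where $Q_v$ meets $C$. Suppose that $|y-v|>\kappa+\sqrt d$, and consider the point of the segment $yv$ at distance $\kappa+\sqrt d$ from $y$. The site nearest to this point is occupied, and its distance from $v$ is less than $|y-v|-\kappa\le n(v)$. This is impossible, so $C$ meets $B_{2\kappa}(y)$. If $B_{4\kappa}(y)\subset\Omega$, then $C$ contains a cell meeting $B_{2\kappa}(y)$, proving (a).

For (b), there are $e^{O(n)}$ connected sets to consider, and any $n/2$ sites include $cn$ whose niceness events are independent.
\end{proof}

\section{Reduction to a density estimate}\label{reduction}

Fix $0<p<1$ with $\theta(p)>0$. Let $\eps_0$ be a small constant, and take $m$ large enough that $\Pr(|C_\infty\cap B_m|=0)\le\eps_0/2$. For $s\ge m$ define the \emph{typical density} $\rho(s)>0$, in the untruncated model, by
\begin{equation}\label{rho}
 \E\exp\Bigl(-\frac{|C(B_m,B_s)|}{\rho(s)s^d}\Bigr)=\eps_0 .
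\end{equation}
Note that $\rho(s)s^d$ is non-decreasing, and that $\rho(s)\le1$ if $\eps_0$ is small. Put
\[
 \rho_r=\inf_{m\le s\le r}\rho(s).
\]
When working at scale $r$ we truncate at $L=\log r$, although $C_\infty$ always refers to the original model.

A \emph{shell of width $s$} is a set $\Sigma=\{0\le f\le s\}$, where $f(x)=a-|x-z|$ for some $a$ and $z$. A \emph{setting} consists of a shell, a domain $\Omega\supset\Sigma$ of diameter at most $2r$, a point $o\in\Omega$ with $f(o)\le0$, and arbitrary fixed values of $X_v$ for all sites outside $U=\{v:0<f(v)<s\}$. We write $\Pr_\Sigma$ for the resulting law and $C$ for $C(o,\Omega)$, and say that $C$ \emph{crosses} if it meets $\{f=s\}$.

\begin{theorem}\label{density}
If $\eps_0$ is small enough, and then $m$ is large enough, there is a $c_1>0$ with the following property. For all large $r$ and every setting of width $s\in[\sqrt r,r]$,
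\[
 \Pr_\Sigma\bigl(C\text{ crosses and }|C\cap\Sigma|<c_1\rho_rs^d\bigr)\le1/3 .
\]
\end{theorem}

We assume this result for the rest of the section. Our first step is to reduce the error probability without losing density.

\begin{lemma}\label{core}
For $0<a<b\le1$ there is a $c>0$ such that, as $r\to\infty$,
\[
 \Pr\bigl(0\in C_\infty,\ |C(0,B_{br})\setminus B_{ar}|<c\rho_rr^d\bigr)\to0 .
\]
\end{lemma}
\begin{proof}
Fix a large $n$. Put $s=(b-a)r/(3n)$ and $r_j=ar+(3j-2)s$ for $1\le j\le n$. On each sphere $\partial B_{r_j}$ choose at least $c(r/s)^{d-1}$ points $z$ with the balls $B_s(z)$ disjoint. Call such a point \emph{thin} if $C(0,B_{r_j+s})$ meets $B_{s/2}(z)$ but has volume less than $c_1\rho_r(s/2)^d$ in $B_s(z)$.

Given the $X_v$ with $|v|\le r_j-s$, each point on the $j$th sphere is thin with probability at most $1/3$, by Theorem~\ref{density}. So with conditional probability at least $1/2$, at most two thirds of them are thin. This event is determined by the $X_v$ with $|v|\le r_{j+1}-s$. Hence, with probability at least $1-e^{-cn}$, it holds for at least $n/4$ values of $j$.

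By Lemma~\ref{reach}, apart from an event of probability $o(1)$, if $0\in C_\infty$ then all the balls $B_{s/2}(z)$ are met. The total volume is then at least $cn(r/s)^{d-1}\rho_rs^d\ge c\rho_rr^d$, with $c$ independent of $n$. Now let $n\to\infty$.
\end{proof}

The next lemma shows that the density cannot decay. If it did, then at a scale where it reached a new minimum a cluster could contain only boundedly many large pieces. Harris's inequality forces one of these to be essentially predetermined, and this is incompatible with rotational invariance.

\begin{lemma}\label{fat}
$\inf_s\rho(s)>0$.
\end{lemma}
\begin{proof}
Suppose not, and let $r\to\infty$ along a sequence with $\rho(r)\le2\rho_r\to0$. Put $V=\rho_rr^d=o(r^d)$, $u=r/100$, $\Omega=B_{40u}$ and $C_a=C(a,\Omega)$. With $A=2\log(4/\eps_0)$, let
\[
 \LL=\{a\in C_\infty\cap\Omega:\ |C_a|\le AV\}.
\]
By \eqref{rho}, $\Pr(|C(B_m,B_r)|\le AV)\ge3\eps_0/4$ in the untruncated model. With probability at least $\eps_0/4$ we also have $|C_\infty\cap B_m|>0$, so the expectation of $|C_\infty\cap B_m|$ on this event is bounded below. By Fubini's theorem and translation invariance, $\Pr(a\in C_\infty,\ |C(a,B_{r/2}(a))|\le AV)\ge c$ for every $a$. Hence
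\begin{equation}\label{light}
 \E|\LL\cap B_u|\ge cr^d .
\end{equation}

A random set is \emph{negligible} if its expected volume is $o(r^d)$, and `almost all' means all but a negligible set. We shall use the following form of mass transport. If $\mathcal E$ is negligible and $c>0$, then
\begin{equation}\label{mt}
 |C_a\cap\mathcal E|<cV\quad\text{for almost all }a\in\LL,
\end{equation}
since the exceptions have volume at most $(A/c)|\mathcal E|$.

By Lemma~\ref{core} there is a $c_2>0$ such that almost all $x\in C_\infty\cap\Omega$ satisfy
\[
 |C(x,B_u(x))|\ge c_2V\quad\text{and}\quad|C(x,B_{30u}(x))\setminus B_{20u}(x)|\ge c_2V.
\]
Let $\Omega'=\{8u\le|x|\le40u\}$. A \emph{piece} is a component of $\BB\cap\Omega'$ of volume at least $c_2V$. The pieces are determined by $\xi=(X_v)_{|v|\ge7u}$. Apply the second inequality to $a$ and then, using \eqref{mt}, the first to some $x\in C_a$ with $17u\le|x|\le33u$. This shows that
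\begin{equation}\label{piece}
 C_a\text{ contains a piece for almost all }a\in\LL\cap B_{3u}.
\end{equation}
For $a\in\LL$, it contains at most $K=\lceil A/c_2\rceil$ pieces.

For $a\in B_{2u}$, let $D(a)$ be the piece $D$ maximizing $\Pr(B_M(a)\con D\text{ in }\Omega\mid\xi)$, with ties broken by a fixed rule. (It is undefined if there are no pieces.)

\begin{claim*}
If $M\to\infty$ slowly enough, then $D(a)\subset C_a$ for almost all $a\in\LL\cap B_{2u}$.
\end{claim*}

Fix $M$ for now, and consider the components of $\BB\cap\Omega$ that meet both $B_M(a)$ and $\Omega'$. Let $\mathsf L_a$ be the event that their total volume is at most $AV$, and $\mathsf M_a$ the event that none of them contains a piece. Given $\xi$, both events are decreasing. If both hold, then every point of $C_\infty\cap B_M(a)$ is an exception to \eqref{piece}. So the average of $\Pr(\mathsf L_a\cap\mathsf M_a)$ over $a\in B_{2u}$ is at most $\Pr(|C_\infty\cap B_M|<1)+o(1)$.

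Fix $\eps>0$, put $\omega=\log(1/\eps)$, and for a family $\mathcal D$ of pieces let
\[
 w(\mathcal D)=-\log\Pr\bigl(B_M(a)\ncon\textstyle\bigcup\mathcal D\text{ in }\Omega\mid\xi\bigr).
\]
By Harris's inequality $w$ is subadditive. There are three cases.
\begin{itemize}
\item Some piece has weight at least $\omega$. Then $\Pr(B_M(a)\ncon D(a)\mid\xi)\le\eps$.
\item The family of all pieces has weight less than $2(K+1)\omega$. Then Harris's inequality gives $\Pr(\mathsf L_a\mid\xi)\le\eps^{-2(K+1)}\Pr(\mathsf L_a\cap\mathsf M_a\mid\xi)$.
\item Otherwise, we can choose greedily $K+1$ disjoint families with weights in $[\omega,2\omega)$. If $\mathsf L_a$ holds, then $B_M(a)$ fails to be joined to one of these families, so $\Pr(\mathsf L_a\mid\xi)\le(K+1)\eps$.
\end{itemize}
If $a\in C_\infty$ and $\mathsf U_a(M,u)$ holds, then $C_a$ is the only component under consideration. Therefore
\[
 \Pr(a\in\LL,\ D(a)\not\subset C_a)\le(K+1)\eps+\eps^{-2(K+1)}\Pr(\mathsf L_a\cap\mathsf M_a)+o(1).
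\]
Averaging over $a$ and letting $r\to\infty$, $M\to\infty$ and $\eps\to0$ in that order proves the claim.

\medskip
The sets $S_D=\{x\in B_{2u}:D(x)=D\}$ are disjoint and determined by $\xi$. Fix $\zeta>0$. Call $D$ \emph{minor} if $|S_D|\le\zeta r^d$, and call $x\in\LL\cap B_{2u}$ \emph{regular} if $D(x)$ is minor and contained in $C_x$. Only $O(1/\zeta)$ pieces are not minor, and the points $x\in\LL$ with $C_x$ containing a given piece have volume at most $AV=o(r^d)$. So almost all $x\in\LL\cap B_{2u}$ are regular.

Put $u'=u/(2K+3)$. By Lemma~\ref{core} and \eqref{mt}, for almost all $a\in\LL\cap B_u$ the regular points of $C(a,B_u(a))$ have volume at least $c_3V$ in each of the $K+1$ annuli
\[
 (2i+1)u'\le|x-a|\le(2i+2)u',\qquad 0\le i\le K.
\]
Here $c_3>0$ does not depend on $\zeta$. On these points $D(\cdot)$ takes at most $K$ values. So one value is taken on volume at least $c_3V/K$ in each of two different annuli.

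Let $\Pi$ be the set of pairs $(x,y)$ that lie in the same set $S_D$, with $D$ minor, and satisfy
\begin{equation}\label{pair}
 |x-y|\ge u',\qquad y\in C(x,B_{2u}(x)),\qquad |C(x,B_{2u}(x))|\le AV.
\end{equation}
Almost every $a\in\LL\cap B_u$ supplies a subset of $\Pi$ of measure at least $(c_3V/K)^2$, and each pair arises from a set of $a$ of volume at most $AV$. By \eqref{light}, $\E|\Pi|\ge c_4Vr^d$ for large $r$, with $c_4>0$ independent of $\zeta$.

On the other hand, the event \eqref{pair} is independent of $\xi$. Its probability is $g(y-x)$, where $g$ is radial, vanishes for $|y-x|<u'$, and has integral at most $AV$. As $d\ge2$, the Fourier transform of the uniform measure on a sphere tends to zero at infinity. So for each $\eps>0$ there is a $T$ such that $|\hat g|\le\eps AV$ outside $B_{T/u'}$. By Plancherel's theorem, for any bounded measurable set $S$,
\[
 \iint_{S\times S}g(y-x)\,dx\,dy\le AV\bigl(\eps|S|+O((T/u')^d)|S|^2\bigr).
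\]
Summing over the minor pieces, $\E|\Pi|=O\bigl((\eps+T^d\zeta)Vr^d\bigr)$. Choosing first $\eps$ and then $\zeta$ small gives a contradiction.
\end{proof}

\begin{lemma}\label{lro}
As $|x|\to\infty$, $\Pr\bigl(0,x\in C_\infty,\ 0\ncon x\text{ in }B_{|x|}(x/2)\bigr)\to0$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{core} and~\ref{fat} and rotational invariance, for every large $s$ there is an $s'\in[s/2,s]$ such that $\Pr(0\con y\text{ in }B_s)\ge c$ whenever $|y|=s'$. If $|y_1-y_2|\le s$, some point is at distance $s'$ from both $y_1$ and $y_2$. So, by Harris's inequality,
\begin{equation}\label{two}
 \Pr\bigl(y_1\con y_2\text{ in }B_s(y_1)\cup B_s(y_2)\bigr)\ge c .
\end{equation}

Put $r=|x|$ and $z=x/2$, and fix $n$. For $1\le j\le n$ let $s_j=4^{-j}r/10$ and
\[
 \Sigma_j=\{3s_j\le|y-z|\le4s_j\},\qquad\Omega_j=\{5s_j/2\le|y-z|\le r\}.
\]
Let $F_j$ be the event that both $0$ and $x$ are joined in $\Omega_j$ to $B_{3s_j}(z)$, but not to each other. Condition on all $X_v$ except those with $2s_j<|v-z|<5s_j$. This determines $F_1,\dots,F_{j-1}$.

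If one of the two connections in $F_j$ has conditional probability below $1/2$, then so does $F_j$. Otherwise, by Theorem~\ref{density} and Lemma~\ref{fat}, both $C(0,\Omega_j)$ and $C(x,\Omega_j)$ have conditional expected volume at least $cs_j^d$ in $\Sigma_j$. So there are $y_1,y_2\in\Sigma_j$ for which $0\con y_1$ and $x\con y_2$ each have conditional probability at least $c$. By a bounded number of applications of \eqref{two} with $s=s_j/2$, the points $y_1$ and $y_2$ are joined within distance $s_j/2$ of $\Sigma_j$ with probability at least $c$. This last event is unaffected by the conditioning. By Harris's inequality, $0\con x$ in $\Omega_j$ with conditional probability at least $c$.

In both cases $F_j$ has conditional probability at most $1-c$. Hence $\Pr(\bigcap_jF_j)\le(1-c)^n$, with $c$ independent of $n$. By Lemma~\ref{reach}, the event in the statement implies $\bigcap_jF_j$ up to probability $o(1)$.
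\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(i)}]
Suppose that $0<p<1$ and $\theta(p)>0$. Call $v\in r\Z^d$ \emph{open} if
\begin{itemize}
\item $\mathsf U_v(M,r/4)$ holds;
\item $B_M(v)\con B_M(v')$ in $B_{2r}(v)$ for each of the $2d$ nearest points $v'\in r\Z^d$;
\item every point of $B_{2r}(v)$ is within distance $r$ of $\PP$.
\end{itemize}
This event depends only on the points of $\PP$ within distance $3r$ of $v$. An infinite nearest-neighbour path of open points yields an unbounded black component. By~\cite{LSS}, there is an $\eps=\eps(d)>0$ such that a path of this kind exists a.s.\ whenever $\Pr(v\text{ is open})>1-\eps$.

By ergodicity, $C_\infty$ meets $B_M\cap\Z^d$ with probability tending to $1$ as $M\to\infty$. So, by Lemma~\ref{lro}, we have $\Pr(v\text{ is open})>1-\eps$ if $M$ and then $r$ are large. This probability is continuous in $p$, so the inequality also holds at some $p'<p$. Thus $p>\pH$. The same inequality is trivial at $p=1$ for large $r$, so $\pH<1$. Since $\theta(0)=0$, we conclude that $\theta(p)>0$ exactly when $p>\pH$.

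The function $\theta$ is a decreasing limit of the continuous non-decreasing functions $\theta_n(p)=\Pr(0\con\partial B_n)$, so it is right-continuous. For left-continuity at $p>\pH$ we argue as in~\cite{BKe}. Couple all parameters by giving the cells uniform labels. If $C_0$ is unbounded at $p$, then by Lemma~\ref{unique} a finite chain of cells, a.s.\ with labels less than $p$, joins $0$ to the unbounded component at $(p+\pH)/2$. So $C_0$ is already unbounded at some $p'<p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(ii)}]
We take $L=\infty$ and follow~\cite{DRT1}. The OSSS inequality~\cite{OSSS} states that, for any algorithm deciding whether $0\con\partial B_n$,
\[
 \theta_n(1-\theta_n)\le\sum_v\delta_vI_v .
\]
Here $\delta_v$ is the probability that $X_v$ is revealed, and $I_v$ the probability that resampling $X_v$ changes the outcome.

Pass from $X_v$ to an independent copy by deleting the old points and inserting the new ones at independent uniform times. The configuration is Poisson at every time. If the presence of a point changes the outcome, then so does switching its colour. The Mecke formula~\cite{LP} and Russo's formula therefore give $\sum_vI_v\le2\theta_n'$.

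Choose $j\in\{1,\dots,n\}$ uniformly and explore $C(\partial B_j,B_n)$, starting with all cubes that meet $\partial B_j$. If $X_v$ is revealed, there is a site $u$ such that $Q_u$ meets $\partial B_j$ or is joined to it, and no site at distance less than $|u-v|-\kappa$ from $u$ is occupied by a black point. The first event is increasing. Since $Q_u$ is entirely black with probability at least $c$, Harris's inequality bounds its probability by $O(\theta_i)$, where $i=\lfloor||u|-j|\rfloor$ and $\theta_0=p$. The second event is decreasing, with probability $O(e^{-c|u-v|^d})$. Using Harris's inequality again and averaging over $j$, we get $\delta_v=O(n^{-1}\sum_{i<n}\theta_i)$. Thus
\[
 \theta_n'\ge\frac{cn\theta_n}{\sum_{i<n}\theta_i}
\]
uniformly on compact subintervals of $(0,1)$. By \cite[Lemma~3.1]{DRT2}, this inequality implies that there is a threshold below which $\theta_n$ decays exponentially and above which $\lim_n\theta_n>0$. So $\theta_n$ decays exponentially for $p<\pH$.

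Tile $\R^d$ by cubes of a large side $s$. Call a cube bad if a black path joins it to distance $s$, or if some point within distance $s$ of it is further than $s$ from $\PP$. Badness has a bounded range of dependence. For $p<\pH$ its probability tends to $0$ as $s\to\infty$. If $C_0$ is large, all cubes meeting it are bad. Let $\mathcal A$ be the set of sites $v$ for which $Q_v$ meets $C_0$. Counting connected sets of cubes shows that $\#\mathcal A$ has an exponential tail, and hence so do the diameter and volume of $C_0$. By continuity at $p=0$, the same argument shows that $\pH>0$.

It remains to bound the number $Z$ of cells. Let $r_v=\lfloor\dist(v,\PP)\rfloor$. The centre of any cell meeting $Q_v$ is within distance $r_v+\kappa$ of $v$. Working in order of decreasing $r_v$, choose greedily a set $I\subset\{v\in\mathcal A:r_v\ge1\}$ such that the open balls in $\R^{d+k}$ with centres $v\in I$ and radii $r_v$ are disjoint. These \emph{small} balls contain no points of $\PP$. All centres of cells of $C_0$ lie in the balls of radius $(3+\kappa)r_v$ about the $v\in I$, or in those of radius $\kappa$ about the $v\in\mathcal A$.

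Consider a fixed choice of $\mathcal A$, $I$ and $(r_v)_{v\in I}$ with $\#\mathcal A\le n$, and let $\sigma$ be the mean number of Poisson points in the small balls. The covering balls contain a Poisson number $Z'$ of points, with mean $O(\sigma+n)$. So, for a small constant $\gamma>0$,
\[
 \E\bigl(e^{\gamma Z'};\ \text{the small balls are empty}\bigr)\le e^{n-\sigma/2}.
\]
Summing over all choices gives $\E(e^{\gamma Z};\ \#\mathcal A\le n)\le e^{O(n)}$. Taking $n=\eps j$ with $\eps$ small shows that $\Pr(Z\ge j)$ decays exponentially in $j$.

In all three cases the constant prefactor can be absorbed into the exponent, since $\Pr(C_0\ne\emptyset)=p<1$. Finally, $\chi(p)<\infty$ for $p<\pH$, so $\pT=\pH$.
\end{proof}

\section{Crossing clusters are dense}\label{heart}

We now prove Theorem~\ref{density}. The following form of the Kozma--Nitzan inequality is proved in \cite[Section~2]{OAI1}; see also~\cite{Bla,BL,Jor}.

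\begin{theorem}\label{kn}
Let the hyperedges of a finite hypergraph be open independently, with arbitrary probabilities in $[0,1]$, an open hyperedge joining all its vertices. For any vertex $o$ and any sets of vertices $A\ne\emptyset$ and $T$,
\[
 \Pr(o\con T)\ge\Pr(o\con A)\min_{a\in A}\Pr(a\con T).
\]
\end{theorem}

To bring our model into this form, declare each black point \emph{hidden} with probability $1/2$, and include these marks in the $X_v$. The \emph{environment} $\eta$ is the set of points that are not hidden, with their colours forgotten. It is a Poisson process, with intensity measure $\nu$, say. Given $\eta$, its points are black independently with probability $q=p/(2-p)$, and the hidden points form an independent Poisson process of intensity $q\nu$. All white points lie in $\eta$, so the truncated black set is
\begin{equation}\label{union}
 \BB=\bigcup_{z\text{ black}}W_z,
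\end{equation}
where the \emph{grain} $W_z$ is defined by \eqref{grain}. Given $\eta$, this is a union of independently present connected sets.

Our first lemma bounds the effect of the environment by that of the colours, an idea taken from~\cite{AGMT}. The quantity $\mathcal V$ is the one used for concentration inequalities in~\cite{BP}. The hidden points are there to control its second term.

\begin{lemma}\label{grad}
Let $0\le g\le1$ be a decreasing function of the coloured process in a bounded set, and let $G(\eta)=\E(g\mid\eta)$. Then, for every $\eta$,
\[
 \mathcal V(\eta):=\sum_{z\in\eta}\bigl(G(\eta)-G(\eta-z)\bigr)_+^2+\int\bigl(G(\eta)-G(\eta+z)\bigr)_+^2\,d\nu(z)\le\frac1q .
\]
\end{lemma}
\begin{proof}
We work conditionally on $\eta$. For $z\in\eta$, monotonicity gives
\[
 G(\eta)-G(\eta-z)\le G(\eta)-\E(g\mid z\text{ is black})=-q^{-1}\operatorname{Cov}(g,1_{z\text{ is black}}).
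\]
These indicators are independent and have variance at most $q$. By Bessel's inequality, the sum is at most $\operatorname{Var}(g)/q$.

Let $a(z)$ be the expected change in $g$ when a black point is added at $z$. By monotonicity, $G(\eta)-G(\eta+z)\le-a(z)$. Now $a$ is the kernel of the first chaos of $g$ with respect to the hidden process, so $q\int a^2\,d\nu\le\operatorname{Var}(g)$; see~\cite{LP}. Finally, $\operatorname{Var}(g)\le1/4$.
\end{proof}

Next we describe the environment seen from a typical explored site. Let $U$ be a finite set of sites. Consider any algorithm that reveals at most $N$ of the variables $X_v$, $v\in U$, one at a time, and let $J$ be the set of sites revealed. Let $\Lambda$ and $Z$ be sets of sites with $Z+\Lambda\subset U$. For a function $F$ of $(X_v)_{v\in\Lambda}$, write $F_y$ for its translate by $y$, and put
\[
 \langle F\rangle=\frac1N\,\E\sum_{y\in J\cap Z}F_y .
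\]

\begin{lemma}\label{explore}
\textup{(a)} If $F$ is the indicator of an event $E$, then $\langle F\rangle\le(\#\Lambda+1)\sqrt{\Pr(E)}$.

\textup{(b)} If $g$ is as in Lemma~\ref{grad} and depends only on $(X_v)_{v\in\Lambda}$, then for $0<t\le1/2$,
\[
 \langle G\rangle\le t^{-1}\sqrt{\E G}+O\bigl(\sqrt{t\log(1/t)}\bigr),
\]
where the implicit constant depends only on $p$.
\end{lemma}

The point of (b) is that there is no dependence on $\Lambda$. We begin with an averaged form of the revealment argument of Schramm and Steif~\cite{SS}, and then use entropy along a semigroup, as in~\cite{OV}.

\begin{proof}
We have $\langle F\rangle=\E(hF)$ for a bounded function $h\ge0$ of $(X_v)_{v\in\Lambda}$ with $\E h\le1$. Let $h=\sum_{S\subset\Lambda}h^S$ be its Hoeffding decomposition, and let $h^{(j)}=\sum_{\#S=j}h^S$. We claim that
\begin{equation}\label{level}
 \|h^{(j)}\|_2^2\le j\qquad(j\ge1).
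\end{equation}

Put $F=h^{(j)}$, and let $\mathcal F$ be the information revealed. Given $\mathcal F$, the unrevealed variables have their original product law. As a function of these, $F_y$ has degree $j$ part $\sum_S(h^S)_y$, summed over the $j$-sets $S$ with $(S+y)\cap J=\emptyset$. This part is orthogonal to the conditional mean of $F_y$. Taking expectations,
\[
 \E\bigl(\E(F_y\mid\mathcal F)^2\bigr)\le\sum_{\#S=j}\Pr\bigl((S+y)\cap J\ne\emptyset\bigr)\|h^S\|_2^2 .
\]
For each $S$, at most $jN$ translates of $S$ meet $J$. So the sum of the left-hand side over $y\in Z$ is at most $jN\|F\|_2^2$. By Cauchy--Schwarz,
\[
 \|F\|_2^2=\langle F\rangle=\frac1N\,\E\sum_{y\in J\cap Z}\E(F_y\mid\mathcal F)\le\sqrt j\,\|F\|_2 ,
\]
which proves \eqref{level}. Hence $\|h\|_2\le\#\Lambda+1$, and (a) follows.

For (b), restrict $\eta$ to the bounded set on which $g$ depends, and let $\bar h=\E(h\mid\eta)$. This projection acts on each $X_v$ separately, so $\bar h$ also satisfies \eqref{level}. Let $T_t$ be the Ornstein--Uhlenbeck semigroup of $\eta$, in which points die at rate $1$ and are born with intensity $\nu$. It is a product over $v$ of semigroups with spectral gap $1$. Therefore
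\begin{equation}\label{smooth}
 \|T_t\bar h\|_2^2\le1+\sum_{j\ge1}je^{-2jt}\le t^{-2}\qquad(0<t\le1/2).
\end{equation}
Put $h_t=1+T_t\bar h$ and $\mathcal H(t)=\E(h_t\log h_t)$. Since $h_t\ge1$ and $\E h_t\le2$, Jensen's inequality and \eqref{smooth} give $0\le\mathcal H(t)\le4\log(2/t)$.

Writing $D_zG=G(\eta+z)-G(\eta)$, we have
\[
 -\frac d{dt}\E(Gh_t)=\int\E(D_zG\,D_zh_t)\,d\nu,\qquad
 -\mathcal H'(t)=\int\E(D_zh_t\,D_z\log h_t)\,d\nu .
\]
To bound the first integral from above, keep only the terms in which $D_zG$ and $D_zh_t$ have the same sign. Apply Cauchy--Schwarz with weight $\mu=\max(h_t(\eta),h_t(\eta+z))$. In the terms kept, $\mu$ is the value of $h_t$ at the configuration where $G$ is larger. So, by the Mecke formula, the integral of $\mu(D_zG)^2$ over these terms is at most $\E(h_t\mathcal V)\le2/q$. Also $(D_zh_t)^2/\mu\le D_zh_t\,D_z\log h_t$. Hence
\[
 -\frac d{dt}\E(Gh_t)\le\sqrt{-2\mathcal H'(t)/q}.
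\]
Integrating over dyadic intervals,
\[
 \E(G\bar h)-\E(G\,T_t\bar h)\le\sqrt{2/q}\,\sum_{i\ge1}\sqrt{2^{-i}t\,\mathcal H(2^{-i}t)}=O\bigl(\sqrt{t\log(1/t)}\bigr).
\]
Finally, $\E(G\,T_t\bar h)\le t^{-1}\sqrt{\E G}$ by \eqref{smooth}.
\end{proof}

We can now define our relays. Let $r$ be large, $L=\log r$ and $\rho=\rho_r$. For $4L\le\Delta\le r$ and a site $y$, put
\[
 G_y=\E\Bigl(\exp\Bigl(-\frac{|C(B_m(y),B_\Delta(y))|}{\rho\Delta^d}\Bigr)\Bigm|\eta\Bigr).
\]
By \eqref{rho}, $\E G_y\le\eps_0+o(1)\le2\eps_0$. Call $y$ \emph{good} (at scale $\Delta$) if
\begin{itemize}
\item $G_y\le1/2$, and
\item $\eta$ has at least one point within distance $m$ of $y$, and at most $n_1$ within distance $3m$.
\end{itemize}
Goodness depends only on $\eta$ within distance $\Delta+L$ of $y$.

Let $R=8^d$. We choose the constants so that, for any algorithm as in Lemma~\ref{explore},
\begin{equation}\label{few}
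 \E\,\#\{y\in J\cap Z:\ y\text{ is not both nice and good}\}\le\frac N{4R},
\end{equation}
provided $U$ contains all sites at distance less than $2\Delta$ from $Z$. There are three contributions, and we make each at most $N/(12R)$. For sites that are not nice, use (a) and the normalization of Section~\ref{basic}. For sites with $G_y>1/2$, use (b), choosing $t$ and then $\eps_0$ small. The second condition for goodness involves $O(m^d)$ sites, and fails with probability at most $e^{-cm^d}$ if $n_1$ is large in terms of $m$. So (a) applies once $m\ge2\kappa$ is large. None of these choices depends on $r$ or $\Delta$. Put $\delta=q^{n_1}/2$.

In a setting of width $\ell$, let $Y=\#(H(C)\cap U)$. Say that $C$ \emph{hits} if it meets $B_m(y)$ for a good site $y$ with $2\Delta\le f(y)\le\ell-2\Delta$.

\begin{lemma}\label{gain}
If $\Pr_\Sigma(C\text{ hits})\ge1/8$, then $\Pr_\Sigma(Y\ge\delta\rho\Delta^d/16)\ge\delta/16$.
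\end{lemma}
\begin{proof}
Let $\Sigma'=\{\Delta\le f\le\ell-\Delta\}$, and note that $Y\ge|C\cap\Sigma'|$. Place an independent Poisson process of \emph{ghosts} in $\Sigma'$, with intensity $1/(\rho\Delta^d)$. We shall show that
\begin{equation}\label{ghost}
 \Pr_\Sigma(C\text{ contains a ghost})\ge\delta\,\Pr_\Sigma(C\text{ hits}).
\end{equation}
This suffices, since the left-hand side is at most $\delta/16+\Pr_\Sigma(|C\cap\Sigma'|\ge\delta\rho\Delta^d/16)$.

Condition on $\eta$, and on $X_v$ for all sites outside $\{2L\le f\le\ell-2L\}$. By \eqref{union}, $\BB\cap\Omega$ is then the union of a fixed set with finitely many components and of independently present grains, each lying entirely in $\Omega$.

Let $y$ be a good site with $2\Delta\le f(y)\le\ell-2\Delta$. Let $E_y$ be the event that all points of $\eta$ within distance $3m$ of $y$ are black, and $C(B_m(y),B_\Delta(y))$ contains a ghost. The first condition makes all of $B_m(y)$ black. The variables determining $E_y$, apart from $\eta$, have not been conditioned on. By Harris's inequality, $E_y$ has conditional probability at least $q^{n_1}(1-G_y)\ge\delta$.

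Realize the ghosts, and the remaining hidden points with $|t|\le L$, by keeping each point of a Poisson process $\Xi_n$, with $n$ times their intensity, with probability $1/n$. Given $\Xi_n$, we have finitely many connected sets: the components of the fixed set and the candidate grains. Each is present independently. Form a hypergraph whose vertices are
\begin{itemize}
\item $o$, the candidate ghosts, and an extra vertex $\tau$;
\item one point from each non-empty intersection of two of our sets;
\item one point from each non-empty intersection of one of our sets with a ball $B_m(y)$, for $y$ as above.
\end{itemize}
Let $A$ consist of the vertices of the last kind. Each set gives a hyperedge, made up of the vertices it contains, which is open when the set is present. Each candidate ghost is joined to $\tau$ by an edge that is open when the ghost is kept.

Almost surely, $o\con\tau$ exactly when $C$ contains a ghost. If $C$ hits then $o\con A$, and $E_y$ implies $a\con\tau$ for every vertex $a\in B_m(y)$. By Theorem~\ref{kn},
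\[
 \Pr(C\text{ contains a ghost}\mid\Xi_n)\ge\Pr(C\text{ hits}\mid\Xi_n)\min_y\Pr(E_y\mid\Xi_n).
\]
Conditioning on $\Xi_n$ multiplies the variance of the $j$th chaos by $n^{-j}$. So each of these finitely many conditional probabilities has variance at most $1/n$, and converges in probability to its mean. Letting $n\to\infty$ and then averaging over the earlier conditioning gives \eqref{ghost}.
\end{proof}

It remains to combine these results. The idea is that either the hull is much larger near the outside of a shell than in the middle, in which case it is large, or it is not, in which case \eqref{few} provides a relay.

\begin{proof}[Proof of Theorem~\ref{density}]
Taking suprema over all settings of width $\ell$, define
\begin{align*}
 \psi(\ell,N)&=\sup\Pr_\Sigma(C\text{ crosses},\ Y<N),\\
 \phi(\ell,N)&=\sup\Pr_\Sigma(C\text{ crosses},\ Y<N,\ C\text{ does not hit}).
\end{align*}
The second quantity depends on $\Delta$. Both are non-increasing in $\ell$, and $\phi\le\psi$. For every integer $j\ge1$ we have
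\begin{equation}\label{power}
 \psi(j(\ell+3L),N)\le\psi(\ell,N)^j,\qquad\phi(j(\ell+3L),N)\le\phi(\ell,N)^j .
\end{equation}
Indeed, put $a_i=i(\ell+3L)$ for $0\le i<j$, and consider the shell $\{a_i\le f\le a_i+\ell\}$ with the domain $\Omega\cap\{f\le a_i+\ell\}$. The event in question for the wide shell implies the corresponding event for each of these. The $i$th event is determined by the $X_v$ with $f(v)\le a_{i+1}$, so \eqref{power} follows by successive conditioning.

Next we show that
\begin{equation}\label{step}
 \phi(\ell+4\Delta,RN)\le\phi(\ell,N)+1/4 .
\end{equation}
Take a setting of width $\ell+4\Delta$, and let $Z$ be the set of sites with $2\Delta<f<\ell+2\Delta$. Explore $C$, treating the fixed variables as known, and stop once $RN$ sites of $U$ have been revealed. Suppose that $C$ crosses, that $Y<RN$, and that $C$ does not hit. If $\#(H(C)\cap Z)<N$, then the event defining $\phi(\ell,N)$ holds for the middle shell $\{2\Delta\le f\le\ell+2\Delta\}$. Otherwise the exploration runs to completion and reveals at least $N$ sites of $Z$. By Lemma~\ref{nice}(a), none of these is both nice and good. By \eqref{few}, with $RN$ in place of $N$, and Markov's inequality, this has probability at most $1/4$. This proves \eqref{step}.

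By \eqref{step} and \eqref{power}, if $\phi(\ell,N)\le1/4$ then $\phi(2\ell+10\Delta,RN)\le1/4$. Fix a power of two $b\ge32/\delta$, and iterate this $\log_2b$ times. We obtain
\[
 \psi(\ell,N)\le1/4\quad\Longrightarrow\quad\phi(\ell',N')\le1/4,
\]
where $\ell'=b(\ell+10\Delta)$ and $N'=b^{3d}N$. Now choose
\[
 \Delta=\max\bigl\{4L,\ (16N'/(\delta\rho))^{1/d}\bigr\},
\]
assuming that this is at most $r$. In a setting of width $\ell'$ where $C$ hits with probability less than $1/8$, we have $\Pr_\Sigma(C\text{ crosses},\ Y<N')\le3/8$. In any other setting of this width, Lemma~\ref{gain} gives $\Pr_\Sigma(Y<N')\le1-\delta/16$. So $\psi(\ell',N')\le1-\delta/16$. Applying \eqref{power} with $j=b$,
\begin{equation}\label{iterate}
 \psi(\ell,N)\le1/4\quad\Longrightarrow\quad\psi\bigl(b^2(\ell+11\Delta),\,b^{3d}N\bigr)\le e^{-2}<1/4 .
\end{equation}

Trivially $\psi(L,1)=0$. Starting from this, \eqref{iterate} gives $\psi(\ell_i,b^{3di})\le1/4$ as long as $\ell_i\le r$, where
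\[
 \ell_0=L,\qquad\ell_i\le A_1\bigl(b^{2i}L+b^{3i}\rho^{-1/d}\bigr)
\]
for a constant $A_1\ge1$. Given $s\in[\sqrt r,r]$, let $i$ be maximal with $A_1b^{3i}\rho^{-1/d}\le s/6$, taking $i=0$ if there is no such $i\ge0$. Then $b^{2i}L\le s^{2/3}\log r=o(s)$, so $\ell_i\le s/3$. Hence
\[
 \psi(s/3,N)\le1/4\quad\text{for }N=b^{3di}\ge c\rho s^d .
\]

Finally, we pass from the hull to the volume. Take a setting of width $s$, and apply the last bound to the middle third of $\Sigma$. Apart from an event of probability at most $1/4$, if $C$ crosses then $H(C)$ has at least $N$ sites in the middle third. Since $H(C)$ is connected and contains a site whose cube contains $o$, each of these sites lies in a component of $H(C)\cap\{s/6<f<5s/6\}$ with at least $s/(7\sqrt d)$ sites. Niceness in this region is unaffected by the fixed variables. By Lemma~\ref{nice}(b) and a union bound over $O(r^d)$ sites, whp at least half the sites of every such component are nice. Lemma~\ref{nice}(a) then gives $|C\cap\Sigma|\ge cN$. The total error probability is $1/4+o(1)\le1/3$, as required.
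\end{proof}

\section{Extensions}

The renormalization in the proof of Theorem~\ref{main}(i) can be confined to a coordinate plane of $r\Z^d$. Thus, for $d\ge3$ and $p>\pH$, there is a.s.\ an unbounded black path in a sufficiently thick slab $\R^2\times[-s,s]^{d-2}$. For $k=0$ this is a result of Dembin and Severo~\cite{DS}.

Our proof does not give a rate at which $\theta(p)$ tends to $0$ as $p\downarrow\pH$. Nor does it cover anisotropic growth, such as the $\ell_1$-model treated in the plane in~\cite{BR2}. Rotational invariance plays no part in Section~\ref{heart}, but it is used in Lemmas~\ref{reach}, \ref{fat} and~\ref{lro}. We expect that $\theta(\pH)=0$ also holds for crystals that grow as cubes in $\R^d$, $d\ge3$, but have not proved this.

\end{document}
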